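\documentclass{llncs}
\usepackage{amsmath,amssymb}
\newtheorem{fact}{Fact}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\wid}{\mathrm{wd}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\PRUNE}{\mathsf{Prune}}
\newcommand{\HYBRID}{\mathsf{FarHybrid}}
\newcommand{\GEAR}{\mathsf{Gear}}
\newcommand{\PAD}{\mathsf{Pad}}
\newcommand{\BASE}{\mathsf{Base}}
\def\head#1{\par\vspace{3pt}\noindent{\bf #1}.}
\def\Proof{\par\noindent{\bf Proof:~}}
\def\QED{\hfill$\blacksquare$\par\medskip}

\begin{document}
\title{The Limits of Bypassing Erd\H{o}s' Girth Conjecture:
Hybrid Stretch at All Distances}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
A $k$-hybrid spanner of an unweighted $n$-vertex graph has stretch $2k-1$ on
adjacent pairs and stretch $k$ on all other pairs. Parter constructed such
spanners with $O(k^2 n^{1+1/k})$ edges. How quickly can the stretch keep falling
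as the distance grows? Chechik and Lifshitz recently obtained
$(O(\log k),O(k))$-spanners with $O(n^{1+1/k}+kn)$ edges, and it has been
conjectured that $(O(1),O(k))$-spanners with $O(n^{1+1/k})$ edges always exist.

We prove that for every $\alpha\ge1$, every graph has a $k$-hybrid spanner with
$O(n^{1+1/k})$ edges that is also an $(O(\alpha),O(k^{1+1/\alpha}))$-spanner. We
then prove an unconditional, nearly matching lower bound, which refutes the
conjecture. With $x=(\log k)/\alpha$, the additive term must be
$\Omega(k)\cdot2^{\Omega(x/\log 2x)}$, against our $O(k)\cdot 2^{x}$. In
particular, the best multiplicative stretch compatible with an additive term
$O(k)$ is $\Theta(\log k)$. For spanners of linear size and additive term
$O(\log n)$, it is $\Theta(\log\log n)$.
\end{abstract}

\section{Introduction}
\subsection{Motivation}
A spanner is a sparse subgraph that approximates the distances of its host graph
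\cite{PS89}. Every $n$-vertex graph has a spanner with stretch $2k-1$ and
$O(n^{1+1/k})$ edges \cite{ADDJS93}, and under the girth conjecture of Erd\H{o}s
\cite{Erdos} this tradeoff cannot be improved. The obstruction, however, is a
single missing edge. It forces a detour of length about $2k$, which for a pair at
distance $d$ amounts to a stretch of only about $1+2k/d$.

Parter \cite{Parter14} exploited this in her \emph{$k$-hybrid spanners}. They
have $O(k^2n^{1+1/k})$ edges, and their stretch drops from $2k-1$ to $k$ as soon
as the two vertices are not adjacent. Under the girth conjecture this is the right
stretch at distance $2$, but the guarantee does not improve at larger distances.
If short cycles were the only obstruction, a pair at distance $d$ could be kept
within distance $2k+O(d)$ for every $d$. This statement, and with it the existence
of $(O(1),O(k))$-spanners with $O(n^{1+1/k})$ edges, is recorded as a conjecture in
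\cite{CL26}, where it is called the ``holy grail'' of this line of work.

We show that the conjecture is false. There is a second obstruction, which takes
over at distances around $k/\log k$. We also construct hybrid spanners that come
close to the resulting bound at every distance.

\subsection{Related Works}
Elkin and Peleg \cite{EP04} constructed $(1+\epsilon,\beta)$-spanners with
$O_{\epsilon,k}(n^{1+1/k})$ edges; see also \cite{TZ06,Pettie09}. Baswana et
al.~\cite{BKMP10} gave $(k,k-1)$-spanners with $O(kn^{1+1/k})$ edges. For every
fixed $\epsilon>0$, Ben-Levy and Parter \cite{BP20} obtained the stretch pairs
$(O(k^\epsilon),O_\epsilon(k))$ and $(O_\epsilon(1),k^{1+\epsilon})$. For a large
constant multiplicative stretch $\alpha$, this approach gives an additive term
$k^{1+O(1/\log\alpha)}$; see Neiman and Shabat \cite{NS21}.

The closest work is that of Chechik and Lifshitz \cite{CL26}. For a given
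$d\le k$, they keep all pairs at distance at most $d$ within distance
$2k+O(d\log d)$, using $O(n^{1+1/k}+(k+d\log d)n)$ edges. This yields
$(O(\log k),O(k))$-spanners with $O(n^{1+1/k}+kn)$ edges. They also construct
$k$-hybrid spanners of the latter size. Popova and Tzalik \cite{PT26} handle
distances $1$ and $2$ with $O(n^{1+1/k})$ edges, and remark without proof that
their method extends to hybrid spanners of that size.

The unconditional lower bounds of Woodruff \cite{Woodruff06}, Abboud and Bodwin
\cite{AB17}, and Abboud, Bodwin and Pettie \cite{ABP18} concern additive and
nearly additive stretch. They do not exclude $(O(1),O(k))$-spanners.

\subsection{Contributions}
Our first result strengthens the hybrid spanner theorem of \cite{Parter14} in both
size and stretch. All hidden constants in it are absolute.

\begin{theorem}[Hybrid spanners]\label{thm:ub}
For every integer $k\ge2$, real $\alpha\ge1$ and unweighted $n$-vertex graph $G$,
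one can construct in expected polynomial time a $k$-hybrid spanner $H$ with
$O(n^{1+1/k})$ edges such that, for all vertices $u,v$,
\[
\dist(u,v,H)\le O(\alpha)\cdot\dist(u,v,G)+O(k^{1+1/\alpha}).
\]
\end{theorem}

Thus the exponent $1+O(1/\log\alpha)$ becomes $1+O(1/\alpha)$, the term $kn$ of
\cite{CL26} disappears, and the stretch at distance $k$ falls from $O(\log k)$ to
$O(\log k/\log\log k)$. Our main result is that little more is possible.

\begin{theorem}[Lower bound for spanners and emulators]\label{thm:lb}
There are absolute constants $c,C>0$ with the following property. Let $k\ge C$,
$1\le\alpha\le\log k$ and $x=(\log k)/\alpha$. For every $n\ge(2x)^{Ck}$ there is
an unweighted $n$-vertex graph in which every $(\alpha,\beta)$-spanner with
\[
\beta\le c\cdot k\cdot 2^{\,cx/\log(2x)}
\]
has at least $n^{1+2/k}$ edges, and every such emulator has at least
$n^{1+2/k}/k^2$ edges.
\end{theorem}

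\begin{corollary}[Tight bounds]\label{cor:tight}
(1) For spanners with $O(n^{1+1/k})$ edges and additive term $O(k)$, the optimal
multiplicative stretch is $\Theta(\log k)$. This remains true if
$O_k(n^{1+1/k})$ edges are allowed.\\
(2) For spanners with $O(n)$ edges and additive term $O(\log n)$, the optimal
multiplicative stretch is $\Theta(\log\log n)$.
\end{corollary}

The lower bounds in the corollary hold for every choice of the constants in the
size and in the additive term. When $x$ is unbounded, the two theorems do not
quite meet: their exponents differ by a factor $O(\log 2x)$. For constant $\alpha$,
for instance, our lower bound is $\beta\ge k^{1+\Omega(1/\log\log k)}$.

\subsection{Preliminaries}
\head{$(\alpha,\beta)$-spanners and emulators}
A subgraph $H\subseteq G$ is an \emph{$(\alpha,\beta)$-spanner} if
$\dist(u,v,H)\le\alpha\cdot\dist(u,v,G)+\beta$ for all $u,v$. An \emph{emulator}
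satisfies the same inequality, but may be any weighted graph on $V(G)$ that does
not shorten distances.

\head{Hybrid spanners}
A subgraph $H$ is a \emph{$k$-hybrid spanner} if $\dist(u,v,H)\le2k-1$ for adjacent
$u,v$, and $\dist(u,v,H)\le k\cdot\dist(u,v,G)$ for all other pairs.

\smallskip
We use the following two results.

\begin{fact}[\cite{PT26}]\label{fc:pt}
Every unweighted $n$-vertex graph has a polynomially constructible subgraph with
$O(n^{1+1/k})$ edges in which pairs at distance $1$ and $2$ are within distance
$2k-1$ and $2k$, respectively.
\end{fact}

\begin{fact}[BK inequality \cite{BK85}]\label{fc:bk}
Sample the elements of a finite set independently, and let $A_1,\dots,A_m$ be
increasing events. The probability that the sample contains $m$ pairwise disjoint
subsets, the $i$th of which guarantees $A_i$, is at most $\prod_i\mathbb P[A_i]$.
\end{fact}

\subsection{Notation}
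We write $|H|$ for the number of edges of a graph or walk $H$, and $G[U]$ for the
subgraph induced by $U$. Logarithms are to base $2$, and $g^{(t)}$ is the $t$th
iterate of a function $g$. Inequalities between matrices are entrywise. We make no
attempt to optimize constants.

\paragraph{Organization.}
Sec.~\ref{sec:ub} proves Thm.~\ref{thm:ub}. Sec.~\ref{sec:lb}, which can be read
independently, proves Thm.~\ref{thm:lb} and then Cor.~\ref{cor:tight}.

\section{Hybrid spanners}\label{sec:ub}
It suffices to treat $\alpha=O(\log k)$ and to obtain the additive term
$O(k^{1+O(1/\alpha)})$, since $\alpha$ can then be rescaled by a constant.

\paragraph{The algorithm.}
Our building block is the top-down pruning of Chechik and Lifshitz \cite{CL26},
with doubly exponential sampling rates as in \cite{TZ06}. We modify it in three
ways. The radii grow at a rate governed by $\alpha$. Each pruning radius is placed
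where the boundary is thin. Finally, the procedure is run twice, so that its
expensive levels operate on only a small set of vertices.

The procedure receives a graph $G'$ with positive edge lengths on a vertex set $U$,
a number $Q\ge1$, and positive integers $t_0,\dots,t_h$. Define
\[
g(r)=r+1+r/\alpha,\qquad r_0=0,\qquad r_{i+1}=2g^{(t_i+1)}(r_i),\qquad
p_i=2^{-i^4}Q^{1-2^i}.
\]

\head{Algorithm $\PRUNE(G',Q,t_0,\dots,t_h)$}
Set $U_h=U$. For $i=h,\dots,0$, perform the following steps, where $\dist_i$
denotes distance in $G'[U_i]$.
\begin{description}
\item[(T1)] Form $Z_i$ by sampling each vertex of $U_i$ independently with
probability $p_i$.
\item[(T2)] Among the radii $g^{(a)}(r_i)$, $0\le a<t_i$, choose $R_i$ to minimize
the number of $v\in U_i$ with $R_i<\dist_i(v,Z_i)\le g(R_i)$.
\item[(T3)] Output a shortest-path forest of $G'[U_i]$, rooted at $Z_i$, that spans
the vertices with $\dist_i(v,Z_i)\le g(R_i)$.
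\item[(T4)] For all distinct $z,z'\in Z_i$ with $\dist_i(z,z')\le r_{i+1}$, output a
shortest $z$--$z'$ path of $G'[U_i]$, called a \emph{link}.
\item[(T5)] Set $U_{i-1}=\{v\in U_i\mid \dist_i(v,Z_i)>R_i\}$.
\end{description}
Since $p_0=1$, we have $U_{-1}=\emptyset$.

\head{Algorithm $\HYBRID$}
Let $Q=n^{1/k}$, $h=\lceil(\log k)^{1/3}\rceil$ and $h'=\lceil\log k\rceil-h$.
\begin{description}
\item[(S1)] Run $\PRUNE(G,Q,t_0,\dots,t_h)$ with $t_i=(i+1)^2$, omitting (T4) for
$i=h$. Let $A=Z_h$ and $r^*=\lceil r_{h+1}\rceil$.
\item[(S2)] Let $G'$ be the graph on $A$ that joins every connected pair $a,b$ by an
edge of length $\dist(a,b,G)/(4r^*)$. Run $\PRUNE$ on $G'$ with $Q'=Q^{2^h}$ and
$t'_0=\dots=t'_{h'}=1$. Replace each output edge by a shortest path of $G$.
\item[(S3)] Let $H$ be the union of the two outputs and the subgraphs of
Fact~\ref{fc:pt} and Lemma~\ref{lem:three} below.
\end{description}
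Primed symbols refer to the run in (S2).

\paragraph{Analysis.}
We first bound the radii and the size. Since $g^{(t)}(r)\le e^{t/\alpha}(r+t)$, we
have $r_{i+1}\le2e^{(t_i+1)/\alpha}(r_i+t_i+1)$. In both runs
$\sum_i(t_i+1)2^{-i}=O(1)$, so $r_i=O(2^i)\exp(\sum_{j<i}(t_j+1)/\alpha)$. As
$h^3+h'=O(\log k)$, this gives
\begin{equation}\label{eq:radii}
r^*=O(2^hk^{O(1/\alpha)})\qquad\mbox{and}\qquad
r^*\cdot r'_{h'+1}=O(k^{1+O(1/\alpha)}).
\end{equation}

\begin{lemma}\label{lem:size}
Steps (S1) and (S2) add $O(n^{1+1/k})$ edges in expectation.
\end{lemma}
\Proof
Consider either run and a level $i$ below the top. Fix $U_{i+1}$ and
$v\in U_{i+1}$, and let $y$ be the number of vertices within $\dist_{i+1}$-distance
$r_{i+1}$ of $v$. The vertex $v$ survives into $U_i$ only if none of these is in
$Z_{i+1}$. Since $y(1-p_{i+1})^y\le1/p_{i+1}$, the expected number of pairs of
$U_i$ within $\dist_i$-distance $r_{i+1}$ is at most $|U|/p_{i+1}$. This bound also
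holds at the top level of (S2), because $1/p'_{h'+1}\ge n$. So the expected number
of links at level $i$ is at most
\[
|U|\cdot p_i^2/p_{i+1}=|U|\cdot Q\cdot2^{(i+1)^4-2i^4},
\]
with $Q'$ in place of $Q$ in the second run.

In (S1), a link of level $i$ has $2^{O((i+1)^3)}$ edges, so the links contribute
$O(nQ)$ edges. The forests contribute at most
$\sum_i(|U_i\setminus U_{i-1}|+n/t_i)=O(n)$.

In (S2), given $A$, there are $O(|A|Q'\log k)$ forest edges and links in
expectation. Each becomes $k^{O(1)}$ edges of $G$, by Eq.~(\ref{eq:radii}).
Finally, $\mathbb E(|A|)\cdot Q'=nQ2^{-h^4}$ and $h^4\ge(\log k)^{4/3}$.
\QED

We turn to the stretch. In either run, let $\ell_i$ be the largest power of two not
exceeding $1+R_i/\alpha$. The $R_i$ increase with $i$, so $\ell_{i-1}$ divides
$\ell_i$.

\begin{lemma}\label{lem:local}
Let $i$ be a level at which (T4) is performed. If $a,b\in U_i$ and
$v\in U_i\setminus U_{i-1}$ have pairwise $\dist_i$-distances at most $\ell_i$, then
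the output contains an $a$--$b$ path of length at most $18\alpha\ell_i$.
\end{lemma}
\Proof
Both $a$ and $b$ are within $R_i+\ell_i\le g(R_i)$ of $Z_i$, so they lie in the
forest. Their roots are within $2g(R_i)+\ell_i\le2g(g(R_i))\le r_{i+1}$ of each
other, and hence are equal or linked. The resulting path has length at most
$4g(R_i)+\ell_i\le9\alpha(1+R_i/\alpha)\le18\alpha\ell_i$.
\QED

\begin{lemma}\label{lem:stretch}
For all $u,v$ we have
$\dist(u,v,H)\le73\alpha\cdot\dist(u,v,G)+O(k^{1+O(1/\alpha)})$.
\end{lemma}
\Proof
For a path $P$ of $G$, let $f(P)$ be the distance in $H$ between its endpoints.

Consider the first run and $i<h$. We claim that $f(P)\le18\alpha\ell_i$ whenever
$P\subseteq G[U_i]$ and $|P|\le\ell_i$. If $P$ meets $U_i\setminus U_{i-1}$, this
is Lemma~\ref{lem:local}. Otherwise $i>0$, and we cut $P$ into at most
$\ell_i/\ell_{i-1}$ pieces of length at most $\ell_{i-1}$ and use induction. Since
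$\ell_{h-1}\le r^*$, it follows that
\begin{equation}\label{eq:low}
f(P)\le18\alpha(|P|+r^*)\qquad\mbox{for every path }P\subseteq G[U_{h-1}].
\end{equation}

Call a vertex \emph{attached} if it lies in the level-$h$ forest of the first run.
Its root is in $A$, at distance at most $r^*$ in $H$. As $g(R_h)\ge R_h+1$, every
unattached vertex and all of its neighbors belong to $U_{h-1}$.

We now claim that $f(P)\le146\alpha r^*\ell'_i$ whenever $|P|\le2r^*\ell'_i$ and the
roots of all attached vertices of $P$ are in $U'_i$. There are three cases.\\
Case (a): $P$ has no attached vertex. Then Eq.~(\ref{eq:low}) applies.\\
Case (b): some root $z$ is in $U'_i\setminus U'_{i-1}$. Let $a,b$ be the roots of
the first and last attached vertices of $P$. The pairwise distances of $a,b,z$ in
$G'[U'_i]$ are at most $(|P|+2r^*)/(4r^*)\le\ell'_i$. By Lemma~\ref{lem:local},
$\dist(a,b,H)\le72\alpha r^*\ell'_i$. The two forest paths add at most $2r^*$. The
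prefix and suffix of $P$ add at most $18\alpha(|P|+2r^*)\le72\alpha r^*\ell'_i$, by
Eq.~(\ref{eq:low}).\\
Case (c): otherwise. Then $i>0$ and all roots are in $U'_{i-1}$. Cut $P$ into at most
$\ell'_i/\ell'_{i-1}$ pieces and use induction.

Cutting a shortest $u$--$v$ path into pieces of length at most $2r^*\ell'_{h'}$ gives
$\dist(u,v,H)\le73\alpha\cdot\dist(u,v,G)+146\alpha r^*\ell'_{h'}$. Since
$\alpha\ell'_{h'}\le\alpha+r'_{h'+1}$ and $2^h\alpha=O(k)$, Eq.~(\ref{eq:radii})
bounds the last term.
\QED

Every integer larger than $1$ is a sum of twos and threes. In view of
Fact~\ref{fc:pt}, the hybrid guarantee therefore reduces to the next lemma. It is
the statement anticipated in \cite{PT26}, and we prove it with one pruning step in
the style of \cite{CL26}.

\begin{lemma}\label{lem:three}
There is a polynomially constructible subgraph with $O(n^{1+1/k})$ edges in which
all pairs at distance $3$ are within distance $3k$.
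\end{lemma}
\Proof
For $k\le10$, take the hybrid spanner of \cite{Parter14}. Otherwise let
$t=\lceil k/2\rceil$ and $b=k^{3/2}\sqrt n$. Call a vertex \emph{dense} if its ball
of radius $t$ has at least $b$ vertices, and greedily choose a set $Z$ of
$O((n/b)\log n)$ vertices meeting all these balls. Add a BFS forest rooted at $Z$,
and a shortest path between every two vertices of $Z$ at distance at most $2t+6$.
This takes $O(n+n(\log n/k)^2)=O(n^{1+1/k})$ edges. The endpoints of any $3$-path
containing a dense vertex are now within distance $4t+9\le3k$.

To handle the other $3$-paths, add the greedy stretch-$k$ spanner \cite{ADDJS93} of
the graph induced by the non-dense vertices. Its girth exceeds $k+1\ge2t$. If it
has a subgraph of minimum degree $\Delta+1$, then $\Delta^t\le b$, so
$\Delta\le b^{2/k}=O(n^{1/k})$. Hence it has $O(n^{1+1/k})$ edges.
\QED

\paragraph{Running time.}
Every step takes polynomial time, and the stretch bounds hold for every outcome of
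the sampling. Repeating until the size is within twice the bound on its expectation
proves Thm.~\ref{thm:ub}.

\section{Lower bound for $(\alpha,\beta)$-spanners and emulators}\label{sec:lb}
As in \cite{Woodruff06,AB17,ABP18}, the hard graph is a layered union of shortest
paths, which we call \emph{lines}. A line writes random bits into a state as it
advances. A walk that bypasses the line has to reproduce these bits, and switching
between lines lets it choose only a few bits per edge. In an ordinary random graph
this rate of choice is constant, so every state is reached in $O(k)$ steps. We make
the rate decay with the length of the walk, in proportion to the rate at which lines
write new bits.

To this end the state is a tree of gears. A gear moves its children in directions
given by signs that it repeatedly forgets. A line always restores the same signs. A
walk that switches lines receives inconsistent signs, and part of its motion cancels
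at each level. This mechanism is inspired by the length contraction in Grigorchuk's
groups of intermediate growth \cite{Grigorchuk84}, although no group theory is used.
We prove the following.

\begin{theorem}\label{thm:core}
Let $s,N\ge1$, $\lambda\ge128$ and $J\ge0$ be integers. Let $\mu=2^{18}\lambda s$
and $d=2\cdot8^J\cdot2^{\lfloor J/\mu\rfloor}$, and suppose that
$12J/\mu\le2^{\lambda/8}$. Then there is a graph on $n_0\le2^{3\mu8^JN}$ vertices in
which every subgraph that keeps all pairs at distance $d$ within distance $sd$ has
at least $2^{\lambda N}n_0/4$ edges.
\end{theorem}

\head{Proof of Theorem \ref{thm:lb}}
Take $s=2\lceil\alpha\rceil$ and $\lambda=128+8\lceil\log x\rceil\le136\log(2x)$. Let
$J$ be the largest integer with $12\mu8^J\le\lambda k$. Then $s8^J=\Theta(k)$, and
for large $k$ we have $\frac14\log k\le J\le\log k$. In particular,
$12J/\mu\le x\le2^{\lambda/8}$.

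For $C\ge136$ we have $n\ge2^{\lambda k}$, so $N=\lfloor4\log n/(\lambda k)\rfloor$
satisfies $n_0\le n$ and $2^{\lambda N}\ge n^{3/k}$. Take $\lfloor n/n_0\rfloor$
disjoint copies of the graph of Thm.~\ref{thm:core}, and add isolated vertices to
reach $n$. If $\beta\le sd/2$, then $\alpha d+\beta\le sd$. An
$(\alpha,\beta)$-spanner therefore has at least $n^{1+3/k}/8\ge n^{1+2/k}$ edges.
Moreover, $sd/2=\Omega(k2^{J/\mu})$ and $J/\mu=\Omega(x/\log(2x))$.

In an emulator, only edges of weight at most $sd\le k^2$ help the pairs at distance
$d$. Replacing these edges by shortest paths, as in \cite{Woodruff06}, produces a
subgraph to which the same bound applies.
\QED

For the proof of Thm.~\ref{thm:core}, fix its parameters and put
$\delta=2^{-\lambda/8}$.

\subsection{The construction}
Call a matrix \emph{flat} if, after permuting its rows and its columns separately,
it is block diagonal, and each block is an $m\times m$ matrix with all entries $1/m$
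($m$ may vary between blocks). A flat matrix $F$ is doubly stochastic and satisfies
$FF^{T}F=F$. Transposes, direct sums and tensor products preserve flatness.

\head{Gadgets}
For $0\le b\le\mu$, a \emph{$b$-gadget} is a finite digraph $D$, whose vertices are
called \emph{states}, such that its random walk matrix $F$ has the following
properties.
\begin{description}
\item[(G1)] $F$ and $F^2$ are flat.
\item[(G2)] Each block of $F$ is labeled \emph{light} or \emph{heavy}, and has order
$2^b$ or $2^\mu$, respectively. Its arcs carry the same label and have \emph{width}
$b$ or $\mu$.
\item[(G3)] Each state is a \emph{rest} state or a \emph{transit} state, and each arc
joins states of different kinds. Every directed two-arc walk between rest states
has one light arc and one heavy arc.
\end{description}
Since $F$ is doubly stochastic, exactly half of the states are rest states.

A \emph{step} traverses an arc forward ($+$) or backward ($-$). The directions of a
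walk $W$ form its \emph{word}. A \emph{run} is a maximal sequence of consecutive
steps in one direction, and a \emph{reversal} is a change of direction. Let
$\rev(W)$ be the number of reversals and $\wid(W)$ the total width of the steps. For
a word $\omega$, let $F_\omega$ be the corresponding product of $F$ (for $+$) and
$F^T$ (for $-$). Then $F_\omega(u,w)$ is the sum of $2^{-\wid(W)}$ over the
$u$--$w$ walks with word $\omega$.

A run consists of rest-to-rest pairs of steps and at most two further steps. Hence
\begin{equation}\label{eq:light}
W\mbox{ has at least }|W|/2-\rev(W)-1\mbox{ light steps.}
\end{equation}

We use three constructions. To \emph{redraw} a coordinate means that there is one
arc for each possible new value.

\head{The gadget $\BASE_b$}
The states are the triples $(y,y',e)\in\{0,1\}^b\times\{0,1\}^\mu\times\{0,1\}$,
at rest when $e=0$. Every arc flips $e$. Arcs leaving rest states are light and
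redraw $y$; the others are heavy and redraw $y'$. This is a $b$-gadget.

\head{The gadget $\PAD(D)$}
Let $D$ be a $\mu$-gadget, so that all its arcs have width $\mu$. For each state $u$
of $D$, create a rest state $(u,0)$, a transit state $(u,1)$, and a light arc
$(u,0)\to(u,1)$. For each arc $u\to w$ of $D$, create a heavy arc $(u,1)\to(w,0)$.
The two-step matrix is a direct sum of two copies of the matrix of $D$, so $\PAD(D)$
is a $0$-gadget.

\head{The gadget $\GEAR(D)$}
Let $D$ be a $b$-gadget with $b<\mu$. A state of $\GEAR(D)$ consists of a
\emph{pointer} $p\in\mathbb Z_{16}$, four \emph{registers}
$\sigma_0,\dots,\sigma_3\in\{+,-\}$ indexed modulo $4$, and eight \emph{children}
$u_0,\dots,u_7$, which are states of $D$. We require that $u_c$ be in transit
exactly when $p=2c+1$. The state is at rest when $p$ is even.

The arcs leaving a state with $p\in\{2c,2c+1\}$ form \emph{sector} $c$. Along such an
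arc the pointer increases by one, and child $c$ makes an arbitrary step in direction
$\sigma_c$. The arc inherits the label of that step. If it is light, the register
$\sigma_{c+2}$ is redrawn. Nothing else changes.

This is a $(b+1)$-gadget. Indeed, each block of its matrix is a block of $D$, doubled
in order if it is light, and (G3) is inherited. For the two-step matrix, fix the
coordinates that do not change. From $p=2c$, we get the two-step matrix of $D$ on
its rest states, or its transpose, tensored with one redraw of $\sigma_{c+2}$. From
$p=2c+1$, the two steps read $\sigma_c$ and $\sigma_{c+1}$, and they act on the
disjoint coordinates $(u_c,\sigma_{c+2})$ and $(u_{c+1},\sigma_{c+3})$. In both
cases we have a tensor product of flat matrices.

\head{The tower}
For $0\le j\le J$, let
\[
b_j=\mu-(j\bmod\mu),\qquad \tau_j=2^{\lfloor j/\mu\rfloor},\qquad
L_j=2\cdot8^j\tau_j .
\]
Thus $d=L_J$ and $L_{j+1}\le16L_j$. Let $D_J=\BASE_{b_J}$, and for $j<J$ let
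\[
D_j=\begin{cases}
\GEAR(\PAD(D_{j+1})),&\mbox{if $\mu$ divides $j+1$;}\\
\GEAR(D_{j+1}),&\mbox{otherwise.}
\end{cases}
\]
Then $D_j$ is a $b_j$-gadget; let $S_j$ be its set of states. A state of $D_0$
contains $8^j$ states of $D_j$, its \emph{level-$j$ components}. It is determined by
them and by at most $16\sum_{i<j}8^i\le3\cdot8^j$ further bits.

\head{Trajectories}
For each gadget in the tower we define a random forward walk $(X_t)_{t\in\mathbb Z}$,
its \emph{trajectory}. For $\BASE_b$ it is the stationary random walk. For $\PAD(D)$,
take a trajectory $Y$ of $D$ and a uniform offset $o\in\{0,1\}$, and put
$X_t=(Y_{\lfloor(t+o)/2\rfloor},(t+o)\bmod2)$.

For $\GEAR(D)$, choose independently a uniform offset $o\in\{0,\dots,15\}$, eight
uniform signs $\varepsilon_c$ indexed modulo $8$, and eight trajectories $Y^c$ of
$D$, each conditioned on $Y^c_0$ being at rest. The pointer at time $t$ is $t+o$.
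Child $c$ is in state $Y^c_0$ at time $-o$, and whenever it moves, it follows $Y^c$
in direction $\varepsilon_c$. The light step of sector $c$ always writes
$\varepsilon_{c+2}$ into $\sigma_{c+2}$. Hence $\sigma_c=\varepsilon_c$ throughout
sector $c$, and this is a valid forward walk.

\begin{lemma}\label{lem:traj}
For every $t$, the triple $(X_t,X_{t+1},X_{t+2})$ is distributed as a two-step random
walk from a uniform state.
\end{lemma}
\Proof
We use induction along the tower; only $\GEAR$ needs an argument. Fix the offset. By
induction and double stochasticity, given the signs, the children are independent and
uniform among the states of the required kind, and the next two steps of each child
are random steps in its direction.

At pointer $2c$, the registers hold $\varepsilon_{c-2},\dots,\varepsilon_{c+1}$. At
pointer $2c+1$ the same is true, except that $\varepsilon_{c+2}$ has replaced
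$\varepsilon_{c-2}$ if the last step was light. That event depends only on
$\varepsilon_c$ and $Y^c$. So the registers are uniform and independent of the
children. A sign written in the next two steps is $\varepsilon_{c+2}$ or
$\varepsilon_{c+3}$ and is not among those held, so it is a fresh uniform sign.
Finally, the pointer is uniform, and all its values have equally many states.
\QED

\begin{lemma}\label{lem:comp}
Fix $j$, and condition a trajectory of $D_0$ on all offsets and signs chosen outside
its level-$j$ components.\\
(1) Each level-$j$ component moves in one direction, and makes exactly two steps
during any $L_j$ consecutive steps.\\
(2) Let $|t-t'|\le L_j$, and let $u_x,w_x$ be the states of the level-$j$ component
$x$ at times $t,t'$. The pairs $(u_x,w_x)$ are independent, and $u_x$ takes each value
with probability at most $2/|S_j|$. Given $u_x$, the law of $w_x$ is
$F_{\omega_x}(u_x,\cdot)$, for a fixed word $\omega_x$ of length at most $2$ with no
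reversal.
\end{lemma}
\Proof
Sixteen consecutive steps of a gear move each child twice, and two consecutive steps
of a pad move the inner gadget once. This gives (1). Under the conditioning, the
components follow independent trajectories of $D_j$, in fixed directions and at fixed
times. Each is conditioned at most on whether it is at rest at time $0$, which
is equivalent to fixing the kind of $u_x$. So (2) follows from (1) and
Lemma~\ref{lem:traj}.
\QED

\head{The graph}
Let $\Sigma=S_0^N$ and $V=\{0,\dots,d\}\times\Sigma$. The first coordinate of a vertex
is its \emph{layer}. A vertex $u$ has $N_j=8^jN$ level-$j$ components $u_x$, and
$n_0=|V|\le(d+1)2^{(2\mu+4)N_J}\le2^{3\mu N_J}$.

Running $N$ independent trajectories of $D_0$ from time $0$ to time $d$ gives a random
path $P=(P_0,\dots,P_d)$ with $P_t$ in layer $t$. Let $\pi$ be its law, and call the
paths in the support of $\pi$ \emph{lines}. \emph{Keep} each line $P$ independently
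with probability
\[
2^{\lambda N}\,|\Sigma|\,\pi(P).
\]
This is at most $1$, since $b_0=\mu$ and Lemma~\ref{lem:traj} give
$\pi(P)\le2^{-\mu N}/|\Sigma|$. Let $G$ be the undirected graph on $V$ formed by the
kept lines.

\subsection{Counting walks in the gadgets}
For a gadget $D$, define the matrix
\[
K^D[\gamma,\nu](u,w)=\sum_{W:\,u\to w}2^{-\wid(W)-\gamma|W|+\nu\cdot\rev(W)},
\]
where the sum includes the empty walk if $u=w$. It decreases with $\gamma$ and
increases with $\nu$. Call $(\gamma,\nu)$ \emph{admissible} if $\nu\ge0$ and
$\gamma-\nu\ge\lambda/8-1$. Our aim is to bound this matrix for $D_j$ by a product of
such matrices for $D_{j+1}$.

A word, or a walk with that word, is \emph{taut} if it has no factor
${+^a}{-^a}{+^a}$ or ${-^a}{+^a}{-^a}$ with $a\in\{1,2\}$. In a taut walk, every run
other than the first and last has length at least $2$. Consequently, every run other
than the first two and last two has length at least $3$.

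\begin{lemma}\label{lem:taut}
If $(\gamma,\nu)$ is admissible, then $K^D[\gamma,\nu](u,w)$ is at most the
contribution of the taut walks to $K^D[\gamma-\delta,\nu](u,w)$.
\end{lemma}
\Proof
Let $z=2^{-\gamma}$ and $\kappa=2^\nu$, so that
$K^D[\gamma,\nu]=\sum_\omega z^{|\omega|}\kappa^{\rev(\omega)}F_\omega$. By (G1),
replacing a factor ${+^a}{-^a}{+^a}$ by $+^a$ does not change $F_\omega$, and likewise
with the signs exchanged. So every word is obtained from a taut word with the same
matrix by substitutions $+\mapsto{+}{-^a}{+^a}$ and $-\mapsto{-}{+^a}{-^a}$. Each
substitution adds exactly two reversals.

Let $y_t$ be the total weight of the substitution trees of depth at most $t$ growing
from one letter. Then $y_0=z$ and $y_{t+1}=z+\kappa^2(y_t^3+y_t^5)$. Admissibility
gives $\kappa z\le2\delta$. So if $y_t\le2z$, then
\[
y_{t+1}\le z(1+40\kappa^2z^2)\le z(1+160\delta^2)\le2^\delta z\le 2z .
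\]
Hence the words obtained from a taut word $\omega$ have total weight at most
$(2^\delta z)^{|\omega|}\kappa^{\rev(\omega)}$.
\QED

The next lemma is the heart of the argument. A reversal of a gear causes two reversals
among its children, and this keeps the parameter $\nu$ from growing.

\begin{lemma}\label{lem:gear}
If $(\gamma,\nu)$ is admissible, then
\[
K^{\GEAR(D)}[\gamma,\nu](u,w)\le2^{2\nu+16}\prod_{c=0}^7
K^D[\gamma+\tfrac12-\delta,\ \tfrac\nu2+4](u_c,w_c).
\]
\end{lemma}
\Proof
Let $W$ be a taut $u$--$w$ walk with $r$ reversals. It induces walks $W_c$ from $u_c$
to $w_c$, of total length $|W|$. Let $r'=\sum_c\rev(W_c)$.

We first show that $r\le r'/2+2$. The two steps at a reversal of $W$ lie in a common
sector $c$, which does not write $\sigma_c$. So they form a reversal of $W_c$, which
we call \emph{direct}. For all but four reversals of $W$, both adjacent runs have
length at least $3$. In that case $W$ enters sector $c$ from a sector $c'=c\pm1$, turns
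around, and steps back into sector $c'$. Neither of these sectors writes $\sigma_{c'}$,
so the steps just before and just after the visit to $c$ form a reversal of $W_{c'}$.
This reversal is not direct, and it encloses exactly one reversal of $W$. Thus
$r'\ge2r-4$.

Next we count the walks $W$ that induce a given tuple $(W_c)$. The word of $W$ is
determined by its first letter and the set of direct reversals. Indeed, the pointer
and the current direction tell us which child moves, and the set tells us whether $W$
reverses after that step. This leaves at most $2^{r'+1}$ words.

The word and the $W_c$ determine the value of every register when it is read. Suppose
that a light step in sector $c$ is followed by four more steps of the same run. Then the
value it writes is read in sector $c\pm2$ before it is overwritten. So at most $4(r+1)$
written values remain free, and they determine $W$.

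Finally, Eq.~(\ref{eq:light}) gives $\wid(W)\ge\sum_c\wid(W_c)+|W|/2-r-1$. In the sum of
Lemma~\ref{lem:taut}, the walks that induce $(W_c)$ therefore contribute at most
\[
2^{r'+1}\cdot2^{5+(5+\nu)(r'/2+2)}\prod_c2^{-\wid(W_c)-(\gamma+1/2-\delta)|W_c|}.
\]
The factor before the product is at most $2^{2\nu+16+(\nu/2+4)r'}$. Summing over the
tuples proves the lemma.
\QED

\begin{lemma}\label{lem:pad}
If $(\gamma,\nu)$ is admissible, then for $e,e'\in\{0,1\}$,
\[
K^{\PAD(D)}[\gamma,\nu]((u,e),(w,e'))\le2^{3\gamma+2\nu+2}\,
K^D[2\gamma-2\delta,\ \gamma+\nu+1](u,w).
\]
\end{lemma}
\Proof
Let $W$ be a taut walk with $r$ reversals. Its heavy steps form a $u$--$w$ walk $W'$ of
$D$ with the same total width and, say, $r'$ reversals. Light and heavy steps alternate
within a run, so $|W|\ge2|W'|-r-1$. Every run other than the first and last contains a
heavy step, so $r\le r'+2$.

The walk $W$ is determined by $W'$ and the number of light steps in each gap before,
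between and after the heavy steps. Consecutive light steps have opposite directions, so
a gap has at most two of them. The parity of every gap is fixed by $W'$, $e$ and $e'$,
and it is odd between heavy steps of the same direction. Thus at most $2^{r'+2}$ walks
$W$ give $W'$. In the sum of Lemma~\ref{lem:taut}, they contribute at most
$2^{r'+2+\gamma(r'+3)+\nu(r'+2)}\cdot2^{-\wid(W')-2(\gamma-\delta)|W'|}$.
\QED

We now fix the parameters along the tower. Let
\[
m_j=\frac{b_j+\mu}2,\qquad
\lambda_j=\frac{\lambda m_j}\mu\in[\lambda/2,\lambda],\qquad
\theta_j=\frac{m_j-1/2}{m_j-3\delta}\in[1-1/\mu,1],
\]
\[
K_j=K^{D_j}[\lambda_j,\tfrac34\lambda_j],\qquad
\widetilde K_j=K^{D_j}[\lambda_j-\delta,\tfrac34\lambda_j].
\]
In both cases of the definition of $D_j$, we have
\begin{equation}\label{eq:m}
m_{j+1}=(\tau_{j+1}/\tau_j)\cdot(m_j-1/2).
\end{equation}

\begin{lemma}\label{lem:kernel}
(1) Every row of $\widetilde K_j$ sums to at most $2$.\\
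(2) For $a\ge1$, the $a$th matrix power of $K_j$ is at most $(2/\delta)^a\widetilde K_j$.\\
(3) For $j<J$ and states $u,w$ of $D_j$, with components $u_c,w_c$ in $D_{j+1}$,
\[
\big(\widetilde K_j(u,w)\big)^{\theta_j}\le2^{40\lambda}\prod_{c=0}^7K_{j+1}(u_c,w_c).
\]
\end{lemma}
\Proof
(1) Each $F_\omega$ is stochastic, so a row sums to at most
$\sum_{M\ge0}2^M2^{-(\lambda_j/4-\delta)M}\le2$.

(2) Concatenating walks loses no reversals. A walk of length $M$ can be cut into $a$
pieces in
$\binom{M+a-1}{a-1}\le2^{\delta M}(1-2^{-\delta})^{-a}\le2^{\delta M}(2/\delta)^a$ ways.

(3) Let $\phi=\tau_{j+1}/\tau_j\in\{1,2\}$. Apply Lemma~\ref{lem:gear}, and if $\phi=2$,
apply Lemma~\ref{lem:pad} to each child. The parameters are admissible because
$\lambda\ge128$. We obtain
$\widetilde K_j(u,w)\le2^{34\lambda}\prod_cK^{D_{j+1}}[\gamma,\nu](u_c,w_c)$, where
\[
\gamma=\phi\cdot(\lambda_j+\tfrac12-3\delta),\qquad
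\nu=\begin{cases}
\frac38\lambda_j+4,&\mbox{if }\phi=1;\\
\frac{11}8\lambda_j+6,&\mbox{if }\phi=2.
\end{cases}
\]
By Eq.~(\ref{eq:light}), a walk of $D_{j+1}$ satisfies
$\wid(W)\le m_{j+1}|W|+\mu(\rev(W)+1)$. Using
$(\sum y_i)^{\theta_j}\le\sum y_i^{\theta_j}$ and $(1-\theta_j)\mu\le1$, we get
\[
\big(K^{D_{j+1}}[\gamma,\nu](u_c,w_c)\big)^{\theta_j}\le
2\,K^{D_{j+1}}[\theta_j(\gamma+m_{j+1})-m_{j+1},\ \nu+1](u_c,w_c).
\]
By Eq.~(\ref{eq:m}),
\[
\gamma+m_{j+1}=\phi(\lambda_j+m_j-3\delta)\ge\phi(1+\lambda/\mu)(m_j-3\delta).
\]
Multiplying by $\theta_j$ gives $\theta_j(\gamma+m_{j+1})\ge m_{j+1}+\lambda_{j+1}$. Also,
$\lambda_{j+1}\ge\phi(\lambda_j-\frac12)$ and $\lambda_j\ge64$ imply
$\nu+1\le\frac34\lambda_{j+1}$. So each factor, raised to the power $\theta_j$, is at
most $2K_{j+1}(u_c,w_c)$.
\QED

\subsection{Bounding the bypasses}
A \emph{route} is a walk in $G$ composed of subpaths, called \emph{segments}, of
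pairwise distinct kept lines. Segments may be traversed in either direction. Let
$T_j(u,w)$ be the minimum length of a $u$--$w$ route whose segments all have length at
most $L_j$, or $\infty$ if there is none. We put $L_{-1}=0$, so that $T_{-1}(u,w)$ is $0$
if $u=w$ and $\infty$ otherwise.

The rates at which routes can make choices are
\[
\rho_0=200\lambda+1/L_0\qquad\mbox{and}\qquad\rho_j=\theta_{j-1}\rho_{j-1}+1/L_j .
\]
To estimate them, let $\Theta_j=\prod_{i<j}\theta_i$. By Eq.~(\ref{eq:m}),
$\Theta_j=\frac{m_j}{\mu\tau_j}\prod_{i<j}(1-3\delta/m_i)^{-1}$. The hypothesis of
Thm.~\ref{thm:core} gives $\sum_{i<j}3\delta/m_i\le6\delta J/\mu\le1/2$, so
$1/(2\tau_j)\le\Theta_j\le2/\tau_j$. Moreover,
$\rho_j/\Theta_j=200\lambda+\sum_{i\le j}1/(L_i\Theta_i)$, and the last sum is at most
$2$. Hence
\begin{equation}\label{eq:rho}
100\lambda/\tau_j\le\rho_j\le402\lambda/\tau_j .
\end{equation}

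\begin{lemma}\label{lem:main}
For $0\le j\le J$ and all $u,w\in V$,
\[
\mathbb E\big(2^{-\rho_jNT_j(u,w)}\big)\le2^{8\lambda N_j}\prod_x\widetilde K_j(u_x,w_x),
\]
where $x$ ranges over the $N_j$ components of level $j$.
\end{lemma}
\Proof
We use induction on $j$. Let $y=2^{-\rho_jN}$, and let $\ell(u,w)$ be the absolute
difference between the layers of $u$ and $w$. Call a segment \emph{long} if its length
is in $(L_{j-1},L_j]$.

\paragraph{Routes without long segments.}
Let $\Phi(u,w)=\mathbb E(y^{T_{j-1}(u,w)})$. We claim that
\begin{equation}\label{eq:phi}
\Phi(u,w)\le2^{-\ell(u,w)/L_j}\cdot2^{6\lambda N_j}\prod_xK_j(u_x,w_x).
\end{equation}
For $j=0$ this holds because the diagonal entries of $K_0$ are at least $1$. For $j>0$,
the bound $T_{j-1}(u,w)\ge\ell(u,w)$ and Jensen's inequality give
\[
\Phi(u,w)\le2^{-\ell(u,w)/L_j}
\Big(\mathbb E\big(2^{-\rho_{j-1}NT_{j-1}(u,w)}\big)\Big)^{\theta_{j-1}}.
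\]
Now apply the induction hypothesis and Lemma~\ref{lem:kernel}(3), and note that
$48N_{j-1}=6N_j$.

\paragraph{A single long segment.}
If $L_{j-1}<\ell(u,w)\le L_j$, let $\Lambda(u,w)$ be $y^{\ell(u,w)}$ times the
probability that some kept line contains $u$ and $w$. Otherwise let $\Lambda(u,w)=0$.
The words of Lemma~\ref{lem:comp}(2) satisfy $F_{\omega_x}\le2^{2\lambda}K_j$, and
$|\Sigma|\le(8|S_j|)^{N_j}$. So that probability is at most
\[
2^{\lambda N}|\Sigma|\prod_x\frac{2\cdot2^{2\lambda}K_j(u_x,w_x)}{|S_j|}
\le2^{4\lambda N_j}\prod_xK_j(u_x,w_x).
\]
A long segment has length at least $L_j/16$, so Eq.~(\ref{eq:rho}) gives
$y^{\ell(u,w)}\le2^{-12\lambda N_j}$. Thus
\begin{equation}\label{eq:lambda}
\Lambda(u,w)\le2^{-8\lambda N_j}\prod_xK_j(u_x,w_x).
\end{equation}

\paragraph{Concatenation.}
If an optimal route for $T_j(u,w)$ has $a$ long segments, their $2a$ endpoints cut it into
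these segments and $a+1$ possibly empty routes without long segments. The $2a+1$ pieces
use disjoint sets of lines. For each of the $a+1$ routes, of length $T$ say, write
$y^T=(1-y)\sum_{t\ge T}y^t$. Then sum over $a$, the cut vertices and the values $t$.
For each choice of these, apply Fact~\ref{fc:bk} to the $a+1$ increasing events of the
form ``$T_{j-1}(v,v')\le t$'' and the $a$ increasing events of the form ``a kept line
contains $v$ and $v'$''. This gives
\[
\mathbb E\big(y^{T_j(u,w)}\big)\le\sum_{a\ge0}\big(\Phi(\Lambda\Phi)^a\big)(u,w).
\]
Substitute Eqs.~(\ref{eq:phi}) and (\ref{eq:lambda}), and sum over the cut vertices in
three parts. The layer of each cut vertex, given the previous one, contributes a factor of
at most $4L_j\le2^{3N_j}$. This is because $\sum_{t\in\mathbb Z}2^{-|t|/L_j}\le4L_j$, and
$\Lambda$ allows at most $2L_j$ layers. The bits of each cut vertex outside its level-$j$
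components contribute a factor of at most $2^{3N_j}$. The sum over the level-$j$
components produces the $(2a+1)$st power of $K_j$ in each component, to which we apply
Lemma~\ref{lem:kernel}(2).

Since $2^6\cdot2/\delta\le2^{\lambda/2}$, the $a$th term is at most
$\prod_x\widetilde K_j(u_x,w_x)$ times
\[
2^{\lambda N_j(6(a+1)-8a+(2a+1)/2)}=2^{\lambda N_j(6.5-a)}.
\]
These factors sum to at most $2^{8\lambda N_j}$.
\QED

For a line $P$, let $G_P$ be the union of the kept lines other than $P$. A pair $t<t'$ is
\emph{bad} for $P$ if $\dist(P_t,P_{t'},G_P)\le2s(t'-t)$.

\begin{lemma}\label{lem:bad}
Draw $P$ from $\pi$, independently of $G$. A given pair with $t'-t=\ell\ge1$ is bad for $P$
with probability at most $\ell^{-3}/16$.
\end{lemma}
\Proof
Let $i$ be the largest index with $2L_i\le\ell$, or $i=0$ if there is none. Let $j\ge0$ be
the smallest index with $L_j\ge\min\{d,2s\ell\}$. Then $i\le j$, $\ell\le32L_i$ and
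$\ell\le L_j\le32s\ell$. It follows that $N_j\le2^{10}sN_i$ and $j-i\le\mu/2$.

Write $u=P_t$ and $w=P_{t'}$, and suppose that the pair is bad. Among the shortest $u$--$w$
paths of $G_P$, take one composed of the fewest subpaths of lines. No line occurs twice,
because lines are shortest paths and we could follow that line between its two occurrences.
So this path is a route. Its segments have length at most $\min\{d,2s\ell\}$, and therefore
$T_j(u,w)\le2s\ell$.

Between times $t$ and $t'$, each level-$i$ component makes a step of width $\mu$. For $i=0$
this is because all steps have that width. For $i>0$, the component makes at least four
consecutive steps by Lemma~\ref{lem:comp}(1), and one of them is heavy. Passing from a gear
to its child lowers the width of a step by at most one, and a pad passes on every step of
positive width unchanged. Hence at least $N_i$ of the level-$j$ components make a step of
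width at least $\mu/2$.

Condition as in Lemma~\ref{lem:comp}. For each of these components $x$, the wide step is the
first or the last of its at most two steps. All arcs leaving a given state have the same
width, as do all arcs entering it, and $F$ is doubly stochastic. So
$F_{\omega_x}(u_x,w_x)\le2^{-\mu/2}$. Thus, given the tuple $(u_x)$, every value of the tuple
$(w_x)$ has probability at most $2^{-\mu N_i/2}$. By Lemma~\ref{lem:kernel}(1),
\[
\mathbb E_{P\sim\pi}\Big(\prod_x\widetilde K_j(u_x,w_x)\Big)\le2^{N_j-\mu N_i/2}.
\]
By Markov's inequality and Lemma~\ref{lem:main}, the pair is bad with probability at most
$2^{2s\ell\rho_jN+9\lambda N_j-\mu N_i/2}$. Since $\ell\le64\cdot8^i\tau_i$ and
$\tau_j\ge\tau_i$, Eq.~(\ref{eq:rho}) gives
\[
2s\ell\rho_jN+9\lambda N_j\le(128\cdot402+9\cdot2^{10})\lambda sN_i\le\mu N_i/4 .
\]
The probability is therefore at most $2^{-\mu8^i/4}$. This is less than $\ell^{-3}/16$, because
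$\ell\le2^{6+4i}$.
\QED

\head{Proof of Theorem \ref{thm:core}}
Let $B(P)$ be the sum of $t'-t$ over the bad pairs of $P$. By Lemma~\ref{lem:bad}, its
expectation over $P\sim\pi$ and $G$ is at most $d\sum_\ell\ell^{-2}/16\le d/8$. For a fixed line
$P$, the value $B(P)$ is independent of whether $P$ is kept. Therefore
\[
\mathbb E\Big(\sum_{P\ \mathrm{kept}}\big(d/2-B(P)\big)\Big)
\ge2^{\lambda N}|\Sigma|\cdot\frac{3d}8\ge2^{\lambda N}n_0/4 .
\]
Fix an outcome $G$ for which the sum is at least this large. Let $H\subseteq G$ keep all pairs at
distance $d$ within distance $sd$.

Let $P$ be a kept line. Its endpoints are at distance $d$, so $H$ joins them by a simple path of
length at most $sd$. Let $e(P)$ be the number of edges of this path that are not in $G_P$. These
edges lie on $P$ and on no other kept line. Removing them leaves subpaths of $G_P$ with endpoints on
$P$, whose layer differences sum to at least $d-e(P)$. The subpaths that join bad pairs contribute at
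most $B(P)$ to this sum. Every other subpath contributes at most its length divided by $2s$, for a
total of at most $d/2$. Hence $e(P)\ge d/2-B(P)$, and
$|H|\ge\sum_Pe(P)\ge2^{\lambda N}n_0/4$.
\QED

\head{Proof of Corollary \ref{cor:tight}}
The upper bounds follow from Thm.~\ref{thm:ub} with $\alpha=\log k$, taking $k=\lceil\log n\rceil$
in part (2). For the lower bounds, fix a constant $B\ge2$. We apply Thm.~\ref{thm:lb} with
$\alpha=(\log k)/x$, where $x$ is a sufficiently large constant depending on $B$.

In part (1), choose $x$ so that $c\,2^{cx/\log(2x)}\ge B$. Then $(\alpha,Bk)$-spanners require
$n^{1+2/k}$ edges.

In part (2), take $k=\lfloor\log n/(C'\log(2x))\rfloor$ with $C'=\max\{C,\log B\}$. Then
$n\ge(2x)^{Ck}$ and $n^{2/k}>B$. For large $x$ and $n$, we also have
$ck2^{cx/\log(2x)}\ge B\log n$. So $(\alpha,B\log n)$-spanners require more than $Bn$ edges, and
$\alpha=\Omega(\log\log n)$.
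\QED

\section{Conclusion}
With $O(n^{1+1/k})$ edges, pairs at distance up to $k/\log k$ can be kept within distance $O(k)$,
as the girth argument suggests. We showed that this range cannot be extended by more than a constant
factor, so $(O(1),O(k))$-spanners of this size do not exist in general. For multiplicative stretch
$\Theta(\alpha)$ and $x=(\log k)/\alpha$, the best additive term lies between
$\Omega(k)\cdot2^{\Omega(x/\log2x)}$ and $O(k)\cdot2^{O(x)}$.

We do not know whether the factor $\log 2x$ is necessary. In our proof it arises because the loss
$\delta$ is incurred at every level, which forces $\lambda$ to grow like $\log x$. In particular, it
remains open whether some constant multiplicative stretch is compatible with an additive term
$k^{1+o(1)}$.

\end{document}
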